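\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{iTheorem}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\tor}{{\mathfrak t}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\mld}{\operatorname{mld}}
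\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Fano cones, Sasaki spheres and Finsler spheres]
{Smoothness of Fano cones and rigidity of Sasaki and Finsler spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We combine the change of polarization of a Sasaki manifold, as developed by
Apostolov, Calderbank and Legendre, with a study of affine lines in its
complex cone. We show that an isolated Fano cone singularity of dimension $m$
whose minimal log discrepancy exceeds $m-1$ is smooth. This is Shokurov's
smoothness conjecture for such cones, and answers a question of Li and Zhou.
It follows that the round metric is the only Sasaki--Einstein metric with the
standard contact structure on a sphere, and that every asymptotically conical
Ricci-flat K\"ahler metric on $\C^m$ is flat. We also attach a Sasaki
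manifold to every Finsler sphere of constant flag curvature $1$, and deduce
that its geodesic flow is conjugate to that of a Katok metric. This extends a
theorem of Bryant, Foulon, Ivanov, Matveev and Ziller from $S^2$ to all
dimensions.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{minimal log discrepancy} $\mld_oV$ of a normal $\Q$-Gorenstein
variety $V$ at a point $o$ is the infimum of the log discrepancies of the
divisors over $V$ with centre $o$. At a smooth point it equals $m=\dim V$.
A conjecture of Shokurov~\cite{Shokurov} predicts that no other points come
close to this value: if $\mld_oV>m-1$, then $V$ should be smooth at $o$. This
is known in dimension at most three (see~\cite{Markushevich}) and for some
special classes, such as local complete intersections~\cite{EM}.

The conjecture has a counterpart in contact geometry. McLean~\cite{McLean}
showed that the minimal discrepancy of an isolated canonical singularity can
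be read off from the Reeb orbits on its link. The link is most accessible when
$V$ is a \emph{Fano cone}, i.e., a klt affine variety with a torus action
contracting it to $o$, for it is then a Sasaki manifold. Li and Zhou studied
this case in two papers. In~\cite{LZ1} they expressed the minimal discrepancy
in terms of closed orbits, and reduced a uniqueness problem for Ricci-flat
K\"ahler metrics on $\C^m$ to Shokurov's conjecture. In~\cite{LZ2} they used
orbifold rational curves to prove that $\mld_oV\leq m$ for isolated Fano
cones. They left open whether equality forces smoothness, and proposed a
characterization of weighted projective spaces which would imply it.

The Sasaki structures which occur in geometric problems are often irregular,
so that they have no quotient on which to look for curves. Apostolov,
Calderbank and Legendre~\cite{ACL}, building on He--Sun~\cite{HeSun}, handle
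irregularity by keeping the complex cone fixed and changing its polarization.
One works with a convenient quasiregular Reeb field, and returns to the given
one by a correspondence $\Theta$ between cone potentials with the same unit
level set. They apply this to extremal Sasaki metrics. Here we use the same
device to pass from Reeb dynamics to algebraic geometry and back, and on the
quasiregular side we replace weighted K-stability by Mori theory.

\subsection*{A smoothness theorem for Fano cones}

Our first result settles Shokurov's conjecture for isolated cones.

\begin{iTheorem}[see Corollary~\ref{c:shokurov}]\label{i:mld}
Let $V$ be a Fano cone of dimension $m\geq2$, smooth away from its vertex $o$.
If $\mld_oV>m-1$, then $V\cong\C^m$.
\end{iTheorem}

We deduce it from a statement about closed Reeb orbits. Each such orbit has a
\emph{discrepancy}, computed from its period and its linearized return map
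(Definition~\ref{d:period}). The word \emph{monotone} below is a positivity
condition on the first Chern class (Definition~\ref{d:monotone}).

\begin{iTheorem}[see Theorem~\ref{t:sasaki}]\label{i:sasaki}
Let $S$ be a compact monotone Sasaki manifold of dimension $2m-1\geq3$,
possibly irregular. If all its closed Reeb orbits have discrepancy greater than
$m-1$, then its cone is $\C^m$, and its contact form is isomorphic to that of
a weighted sphere.
\end{iTheorem}

The proof has three steps. First, we find a polynomial map
$\C\to V\setminus\{o\}$ of least degree, by an affine form of the method of
Mori and Miyaoka--Mori~\cite{Mori,MM}. Such maps are orbifold rational curves
with at most one orbifold point, and the relation between their deformations
and the minimal discrepancy is due to Li and Zhou~\cite{LZ2}. Secondly, the
hypothesis implies that the deformations with fixed leading term form a finite
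cover of $V$, so their velocities define a multivalued vector field of negative
weight on $V$. Thirdly, we show that this vector field has no branching, and
that its flow moves the vertex.

The last step is the main new point. For cones over manifolds it replaces the
birationality argument in the characterization of projective space by Cho,
Miyaoka and Shepherd-Barron~\cite{CMSB,Kebekus}. That argument uses curves
through a general point, whereas our curves may all be forced through an
orbifold point. We borrow two familiar ideas: testing tensors on minimal
rational curves (see~\cite{ADK}), and detecting projective space by vector
fields of negative weight~\cite{MS,Wahl}.

\subsection*{Standard contact spheres and Ricci-flat metrics on
\texorpdfstring{$\C^m$}{C\^{}m}}

Tian~\cite{Tian} asked whether a complete Ricci-flat K\"ahler metric on $\C^m$
with Euclidean volume growth must be flat. The answer is negative for
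$m\geq3$~\cite{YLi,CR,Sz}, but the tangent cones at infinity of these examples
have singular links. For smooth links the answer is positive when
$m=3$~\cite{LZ1}. Together with the index computations of~\cite{McLean,LZ1},
Theorem~\ref{i:mld} removes the restriction on the dimension.

\begin{iTheorem}[see Corollaries~\ref{c:contact} and~\ref{c:flat}]
Let $m\geq2$.
\begin{enumerate}
\item A Sasaki manifold contactomorphic to the standard sphere $S^{2m-1}$ has
cone $\C^m$. If it is Einstein, then it is the round sphere.
\item Every asymptotically conical Ricci-flat K\"ahler metric on $\C^m$ is flat.
\end{enumerate}
\end{iTheorem}

\subsection*{Finsler metrics of constant flag curvature}

Let $W\in\mathfrak{so}(n+1)$ have rotation speeds $0\leq a_j<1$. The
\emph{Katok metric}~\cite{Katok} associated to $W$ is the Finsler metric on the
round sphere $S^n$ with dual norm $|p|+\langle p,Wx\rangle$. It has constant
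flag curvature $1$~\cite{BRS}. There are many other metrics of this
curvature~\cite{Bryant}. Nevertheless, Bryant, Foulon, Ivanov, Matveev and
Ziller~\cite{BFIMZ} proved that on $S^2$ the geodesic flow of each of them is
conjugate to a Katok flow. In higher dimensions they proved complete
integrability, and as far as we know the conjugacy problem has remained open.

\begin{iTheorem}[see Theorem~\ref{t:finsler}]\label{i:finsler}
Let $(M,F)$ be a compact simply connected Finsler manifold of dimension
$n\geq3$ and constant flag curvature $1$. Then there is a diffeomorphism from
its unit sphere bundle to that of a Katok metric on $S^n$ which identifies the
Hilbert forms. In particular, the geodesic flows are smoothly conjugate.
\end{iTheorem}

The unit sphere bundle is Sasakian by Bryant's work~\cite{Bryant}, but the
discrepancies of its orbits are too small for Theorem~\ref{i:sasaki}. We
therefore embed it in a Sasaki manifold of dimension $2n+1$, to which that
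theorem applies. The construction uses adapted complex structures, as
in~\cite{GS,LS} and, for Finsler metrics, \cite{DK}; the way the zero section
is glued in resembles~\cite{LM}. The passage from the round metric to a Katok
metric turns out to be an instance of the correspondence $\Theta$.

\section{Preliminaries on Sasaki manifolds and complex cones}

\subsection{Change of polarization}

Let $S$ be a compact connected Sasaki manifold of dimension $2m-1\geq3$, with
Reeb field $\xi$ and complex cone $V^\circ\cong\R^+\times S$. We put
$d^c=i(\bar\partial-\partial)$. A \emph{cone potential} for $\xi$ is a positive
function $r$ on $V^\circ$ with $\xi r=0$, $(-J\xi)r=r$ and $dd^cr^2>0$. It
defines a Sasaki structure on $r^{-1}(1)$, with contact form $d^c\log r$.

Let $\T$ be a compact torus of automorphisms of $S$ whose Lie algebra $\tor$
contains $\xi$, and let $\tor_+\subset\tor$ be the open cone of Reeb fields. We
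recall the following facts from~\cite[\S2, \S6.1]{ACL}; see
also~\cite{HeSun,vC}.
\begin{itemize}
\item $V=V^\circ\cup\{o\}$ is a normal affine variety on which $\T_\C$ acts.
Each integral $\xi'\in\tor_+$ defines a grading
$\C[V]=\bigoplus_{k\geq0}R_k$ with $R_0=\C$.
\item If $r$ is a $\T$-invariant potential for $\xi'\in\tor_+$, with contact form
$\eta'$, and $\xi''\in\tor_+$, then there is a unique potential $\Theta(r)$ for
$\xi''$ with the same unit level set. Its contact form is $\eta'/\eta'(\xi'')$.
\end{itemize}

\begin{lemma}\label{l:theta}
With this notation, the contact form of any cone potential for $\xi''$ is the
pullback of $\eta'/\eta'(\xi'')$ by a diffeomorphism.
\end{lemma}
\begin{proof}
The potential is $e^\varphi\Theta(r)$ with $\varphi$ basic. On the quotient of
$V^\circ$ by the flow of $J\xi''$ we obtain a path of contact forms
$\eta_t=\eta_0+t\,d^c\varphi$, all with Reeb field $\xi''$, where
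$\eta_0=\eta'/\eta'(\xi'')$. As $d^c\varphi(\xi'')=0$, we can solve
$\iota_{Y_t}d\eta_t=-d^c\varphi$ with $\eta_t(Y_t)=0$. The flow of $Y_t$ pulls
$\eta_t$ back to $\eta_0$.
\end{proof}

\subsection{Periods and their discrepancies}

\begin{defn}\label{d:monotone}
The Sasaki manifold $S$ is \emph{monotone} if, for some $q\geq1$ and $A>0$,
the bundle $K_{V^\circ}^{\otimes q}|_S$ has a continuous nowhere zero section
$\Omega$ with $\exp(t\xi)^*\Omega=e^{iqAt}\Omega$.

A \emph{monotone cone} is a normal affine variety $V=\Spec\bigoplus_{k\geq0}R_k$
of dimension $m\geq2$, with $R_0=\C$ and vertex $o$, such that
$V^\circ=V\setminus\{o\}$ is smooth and $K_{V^\circ}^{\otimes q}$ has a continuous
nowhere zero section $\Omega$ with $\lambda^*\Omega=\lambda^{qA}\Omega$ for
$\lambda\in\C^\times$, where again $A>0$.
\end{defn}

\begin{defn}\label{d:period}
A \emph{period} is a pair $(p,L)$ with $L>0$ such that $\exp(2\pi L\xi)$ fixes
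the point $p$. For a monotone cone, $\xi$ is the generator of the circle action,
and $L$ is then rational. Let $e^{-2\pi i\beta_1},\dots,e^{-2\pi i\beta_m}$, with
$\beta_j\in[0,1)$, be the eigenvalues of $\exp(2\pi L\xi)$ on $T_pV$. The
\emph{discrepancy} of the period is
\[
a(p,L)=AL+\beta_1+\dots+\beta_m .
\]
\end{defn}

For example, on $\C^m$ with weights $w_j$ we have $A=\sum w_j$ and
$a=\sum\lceil w_jL\rceil\geq m$. The next lemma allows us to change the
polarization.

\begin{lemma}\label{l:open}
Let $S$ be monotone, with $a>m-1$ for all periods, and let $\T$ be the closure of
its Reeb flow. Then some integral $\xi'\in\tor_+$ makes $V$ a monotone cone with
$a>m-1$ for all periods.
\end{lemma}
\begin{proof}
By continuity, $\Omega$ is an eigenvector of $\T$. Hence $A$ is the value at
$\xi$ of a linear function on $\tor$, which is positive near $\xi$.

Suppose that $\xi_\nu\to\xi$, and that $\xi_\nu$ has a period $(p_\nu,L_\nu)$
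with $p_\nu\in S$ and $a\leq m-1$. The $L_\nu$ are bounded above because
$A(\xi_\nu)L_\nu\leq a$, and away from zero because $\xi$ has no zeros. A
subsequence thus converges to a period $(p,L)$ of $\xi$. The number
$\beta\in[0,1)$ is a lower semicontinuous function of $e^{-2\pi i\beta}$, so
$a(p,L)\leq m-1$, a contradiction.

The hypothesis therefore holds near $\xi$, and it is unaffected by rescaling.
We take $\xi'$ integral in a nearby direction, and extend $\Omega$ from $S$ by
homogeneity along the orbits of $J\xi'$.
\end{proof}

The following inequality is part of the formula for the minimal discrepancy
in~\cite{LZ1}. We include the short proof.

\begin{lemma}\label{l:mld}
An isolated Fano cone $V$, graded by any integral Reeb field, is a monotone cone,
and $a(p,L)\geq\mld_oV$ for all periods.
\end{lemma}
\begin{proof}
For $q$ divisible enough, the graded module of $q$-canonical forms is free, and
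we take for $\Omega$ a homogeneous generator. Let $(p,L)$ be a period. Choose a
smooth locally closed hypersurface $U\ni p$, transverse to the orbit and
invariant under the stabilizer of $p$, with semi-invariant local coordinates
$y_j$ that $e^{2\pi iL}$ multiplies by $e^{-2\pi i\beta_j}$, $1\leq j<m$. The
orbit direction has $\beta_m=0$. After shrinking $U$, the map
$\C^\times\times U\to V^\circ$, $(u,y)\mapsto u\cdot y$, is \'etale.

Let $v$ be the restriction to $\C(V)$ of the monomial valuation with $v(u)=L$ and
$v(y_j)=\beta_j$. It is divisorial, with centre $o$. A function $g\in R_w$ pulls
back to $u^wg(y)$, and each monomial $y^\alpha$ of $g(y)$ satisfies
$wL+\sum\alpha_j\beta_j\in\Z$. Thus $v=c\ord_E$ for a prime divisor $E$ over $o$
and an integer $c\geq1$. The form $\Omega$ pulls back to
$(u^{A-1}du\wedge dy)^{\otimes q}$ times a unit, so $v$ has log discrepancy
$AL+\sum\beta_j$. Hence $a(p,L)\geq\mld_oV>0$. Taking $L=1$ gives $A>0$.
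\end{proof}

\section{Affine lines in a monotone cone}\label{s:lines}

In this section $V$ is a monotone cone, embedded in $\C^N$ by homogeneous
coordinates $x_i$ of weights $d_i>0$.

\subsection{Breaking}

We need the first definitions over any algebraically closed field $k$, for a
closed subscheme $V_k\subset\A^N_k$ given by weighted homogeneous equations.

\begin{defn}
A \emph{line} is a nonconstant polynomial map
$f\colon\A^1\to V_k\setminus\{0\}$. Its \emph{degree} is
$L(f)=\max_i(\deg f_i)/d_i$. The \emph{order} of a nonzero $f\in k[[s]]^N$ is
$\ord f=\min_i(\ord_sf_i)/d_i$.
\end{defn}

Let $K$ be an algebraic closure of $k((t))$, with its $t$-adic absolute value.

\begin{lemma}\label{l:break}
Let $F\in k[[t,s]]^N$ satisfy the equations of $V_k$, and have no zero in the
open disc $\{s\in K:|s|<1\}$. Suppose that $f=F|_{t=0}$ is nonzero and vanishes at
$s=0$. Then $V_k$ contains a line of degree at most $\ord f$.
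\end{lemma}
\begin{proof}
Put $\|x\|=\max_i|x_i|^{1/d_i}$, and ignore the indices with $F_i=0$. By
Weierstrass preparation, $F_i=t^{e_i}U_i\prod_{c\in Z_i}(s-c)$, where $U_i$ is a
unit and $Z_i$ is a finite multiset in the open disc. If $e_i=0$, then
$\#Z_i=\ord_sf_i$. In particular $Z=\bigcup Z_i$ is nonempty.

Given $s$ in the disc, let $c$ be a nearest point of $Z$. The ultrametric
inequality gives $|c-c'|\leq|s-c'|$ for all $c'\in Z$, so
$\|F(c)\|\leq\|F(s)\|$. Hence $\|F\|$ attains its minimum at some $c_0\in Z$, and
this minimum is positive. For $x<0$, set
\[
\phi(x)=\max_i\frac1{d_i}\Bigl(e_i\log|t|+\sum_{c\in Z_i}\max\{x,\log|c-c_0|\}\Bigr).
\]
This function is convex and piecewise linear. It equals $\log\|F(c_0)\|$ for
$x\ll0$, and has slope $\ord f>0$ near $0$. Let $x_0<0$ be the last point where it
equals $\log\|F(c_0)\|$. Choose $\lambda,\varrho\in K$ with
$\log|\lambda|=\phi(x_0)$ and $\log|\varrho|=x_0$.

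The series $G_i(s)=\lambda^{-d_i}F_i(c_0+\varrho s)$ converge on the closed unit
disc and have Gauss norm at most $1$. They reduce to polynomials $g_i\in k[s]$
satisfying the equations of $V_k$. By the choice of $c_0$, we have
$\|G(s)\|\geq1$ for $|s|\leq1$, so the $g_i$ have no common zero. Moreover,
$g_i\neq0$ exactly when $i$ realizes the maximum at $x_0$, and then $\deg g_i$ is
the number of $c\in Z_i$ with $|c-c_0|\leq|\varrho|$. Thus $L(g)$ is the right
derivative of $\phi$ at $x_0$, which lies in $(0,\ord f]$.
\end{proof}

\subsection{Existence of lines}

\begin{prop}\label{p:exist}
Every monotone cone contains a line.
\end{prop}
\begin{proof}
Choose a smooth projective curve $C$ and a rational map
$f\colon C\dashrightarrow V^\circ$ whose image is not contained in an orbit. After
a finite cover, the divisor $-\sum_c\min_i(\ord_cf_i/d_i)\,[c]$ is integral. It
defines a line bundle $\cL$ such that the $f_i\in H^0(C,\cL^{d_i})$ have no common
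zero. Its degree $\ell$ is positive, since the image of $f$ is not in an orbit.
We regard $f$ as a section of the smooth bundle over $C$ with fibre $V^\circ$
associated to $\cL$. The form $\Omega$ shows that the vertical tangent bundle has
degree $A\ell$ along $f$.

Spread these data out over a finitely generated subring $B\subset\C$, so that
$V^\circ$ remains smooth of relative dimension $m$. Reduce at a closed point of
$\Spec B$, and pass to the algebraic closure $k$ of its residue field. Composing
with powers of Frobenius, we can make $\ell$ arbitrarily large without changing
the genus $g$ or the formula $A\ell$ for the degree.

The tuples in $\bigoplus_iH^0(C,\cL^{d_i})$ satisfying the equations of $V_k$
form an affine cone. By the usual estimate for spaces of
sections~\cite[II.1]{Kollar}, it has an irreducible component $\cN\ni f$ with
\[
\dim\cN\geq A\ell+m(1-g).
\]
Let $b=\lfloor A\ell/2m\rfloor$. For large $\ell$ we have $\dim\cN>mb$ and
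$\ell/b\leq3m/A$. Evaluation at $b$ distinct points maps $\cN$ to $V_k^b$, and the
fibre over the origin contains $0$, so it has positive dimension. Hence some
nonzero $f^*\in\cN$ vanishes at all $b$ points. A nonzero $f_i^*$ has $d_i\ell$
zeros, so at one of these points $\ord f^*\leq\ell/b$. Take a formal arc in $\cN$
through $f^*$ whose generic tuple has no common zero, and apply
Lemma~\ref{l:break} at that point. We obtain a line in $V_k$ of degree at most
$3m/A$.

The lines of degree at most $3m/A$ form a constructible set over $\Spec B$. Its
image contains all closed points, hence also the generic point.
\end{proof}

\subsection{Lines of least degree}

Let $f$ be a line in $V$ of degree $L$. Its \emph{leading term} is
\[
p=\lim_{s\to\infty}s^{-L}\cdot f(s)\in V^\circ .
\]
Thus $p_i$ is the coefficient of $s^{d_iL}$ in $f_i$, and is zero unless
$d_iL\in\Z$. In particular $(p,L)$ is a period. Write $L=k/e$ with positive
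integers $k,e$, and $s=\sigma^{-e}$. Then $h(\sigma)=\sigma^k\cdot f(\sigma^{-e})$
is holomorphic near $0$, with $h(0)=p$ and $h(\zeta\sigma)=\zeta^k\cdot h(\sigma)$
for $\zeta\in\mu_e$.

We extend $f^*TV$ to a vector bundle $\cE_f$ on $\PP^1$ by declaring that a
vector field $\nu$ along $f$ is regular at infinity if $(s^{-L})_*\nu\to0$. Choose
coordinates at $p$ which diagonalize $e^{2\pi iL}$, with coordinate vector fields
$\partial_j$. The $j$th component of $(s^{-L})_*\nu$ is $s^{\beta_j}$ times a
single-valued function of $s$. Hence $\cE_f$ has a frame $\nu_1,\dots,\nu_m$ near
infinity with
\begin{equation}\label{e:frame}
(s^{-L})_*\nu_j=s^{\beta_j-1}\partial_j .
\end{equation}

Let $\cM(p,L)$ be the affine variety of polynomial maps $\C\to V$ with
$\deg f_i\leq d_iL$ and leading term $p$. We allow them to meet $o$. The lines form
an open subset of it.

\begin{lemma}\label{l:dim}
We have $\deg\cE_f=a(p,L)-m$; in particular $a(p,L)$ is an integer. Moreover,
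$\dim_f\cM(p,L)\geq a(p,L)$.
\end{lemma}
\begin{proof}
The form $\Omega$ trivializes $(\det\cE_f)^{\otimes q}$ continuously over $\C$.
By~\eqref{e:frame}, its value on the frame at infinity is $s^{q(a-m)}(c+o(1))$
with $c\neq0$. This gives the degree.

Glue two copies of $\C\times V^\circ$ by the action of $\sigma^k$ to obtain a
smooth bundle over the $\sigma$-sphere, with an action of $\mu_e$. The lines in
$\cM(p,L)$ are its $\mu_e$-invariant sections taking the value $p$ at $\sigma=0$.
Their deformation and obstruction spaces are the $\mu_e$-invariant parts of those
for all such sections, namely $H^0(\cE_f)$ and $H^1(\cE_f)$. The dimension is
therefore at least $\chi(\cE_f)=a(p,L)$.
\end{proof}

The degrees of lines form a discrete set. From now on we fix a line of least
degree $L$, with leading term $p$. Let $\cM$ be an irreducible component of
$\cM(p,L)$ through it of dimension at least $a(p,L)$, and put $\ev(f)=f(0)$.

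The component $\cM$ is preserved by the translations $f\mapsto f(\cdot+c)$. It is
also preserved by the scalings $f\mapsto\lambda\cdot f(\lambda^{-1/L}\,\cdot\,)$,
which form an action of a finite cover of $\C^\times$. The coefficient of $s^j$ in
$f_i$ has weight $d_i-j/L$, which is positive unless this is a leading
coefficient. So $\cM$ is a cone with vertex $f_0(s)=s^L\cdot p$, and $\ev$ is
equivariant.

\begin{prop}\label{p:finite}
The map $\ev\colon\cM\to V$ is finite. If $a(p,L)\geq m$, then it is surjective,
and $\cE_f$ is trivial for general $f\in\cM$.
\end{prop}
\begin{proof}
If $f\in\cM\setminus\{f_0\}$ and $f(0)=o$, then $\ord f<L$. Lines are dense in
$\cM$, so Lemma~\ref{l:break} produces a line of degree less than $L$, which is
impossible. Hence $\ev^{-1}(o)=\{f_0\}$, and a graded morphism with this property
is finite.

If $a(p,L)\geq m$, it follows that $\dim\cM=a(p,L)=m$, so $\ev$ is surjective and
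$\deg\cE_f=0$. At a general $f$ the map $\ev$ is \'etale. Tangent vectors to $\cM$
are sections of $\cE_f$, so we get a map $\cO^m\to\cE_f$ which is an isomorphism
at $s=0$. By degree, it is an isomorphism everywhere.
\end{proof}

\section{Vector fields of negative weight and smoothness}

We keep the notation of Proposition~\ref{p:finite}, and assume until the end of
the proof of Proposition~\ref{p:quotient} that $a(p,L)\geq m$.

\subsection{Tensors of critical weight}

A section $Q$ of $(TV^\circ)^{\otimes k}$ has \emph{weight} $-\omega$ if
$\lambda_*Q(x)=\lambda^\omega Q(\lambda\cdot x)$. For $k=1$, this means that the
derivation $Q$ lowers degrees by $\omega$.

\begin{lemma}\label{l:tensor}
A nonzero regular section $Q$ of $(TV^\circ)^{\otimes k}$ of weight $-k/L$
vanishes on no divisor.
\end{lemma}
\begin{proof}
Let $f\in\cM$ be a general line. By homogeneity,
$(s^{-L})_*Q(f(s))=s^{-k}Q(s^{-L}\cdot f(s))$. Write $Q_I$ for the components of
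$Q$ near $p$, where $I=(j_1,\dots,j_k)$. By~\eqref{e:frame}, the components of
$f^*Q$ in the frame at infinity are
\[
s^{-(\beta_{j_1}+\dots+\beta_{j_k})}\,Q_I\bigl(s^{-L}\cdot f(s)\bigr).
\]
They are bounded, so $f^*Q$ is a global section of the trivial bundle
$\cE_f^{\otimes k}$. It is nonzero because $\ev$ is dominant, so it has no zero
on $\PP^1$. Thus $Q$ has no zero on $f(\C)$, and $Q(p)\neq0$.

Suppose that $Q$ vanishes on a prime divisor, with closure $B$ in $V$. Being a
component of the zero set of $Q$, it is $\C^\times$-invariant. Let $B'$ be a
component of $\ev^{-1}(B)$ of dimension $m-1$. If $B'$ is invariant under
translations, then any $f\in B'$ has image in $B$. Its leading term $p$ then lies
in $B$, contrary to $Q(p)\neq0$. Otherwise the translates of $B'$ are dense in
$\cM$, so a general line in $\cM$ meets $B$. This is again a contradiction.
\end{proof}

\subsection{The velocity field}

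\begin{prop}\label{p:quotient}
If a line of least degree has $a(p,L)\geq m$, then $V\cong\C^m/\Gamma$. Here
$\Gamma$ is a finite linear group acting freely on $\C^m\setminus\{0\}$, and the
grading of $V$ comes from a linear action commuting with $\Gamma$.
\end{prop}
\begin{proof}
Let $\delta$ be the degree of $\ev$. Take a component of the $\delta$-fold fibre
product of $\cM$ over $V$ which dominates $V$, and whose general point
$(f_1,\dots,f_\delta)$ has distinct entries. Let $\pi\colon\tilde\cM\to V$ be its
normalization. This is the Galois closure of $\ev$. It is a normal affine cone,
and its Galois group $G$ permutes the $f_j$ and commutes with the scalings.

The velocities $D_j=f_j'(0)$ are sections of $\pi^*TV$ over $\pi^{-1}(V^\circ)$.
They are nonzero, have weight $-1/L$, and are permuted by $G$. Number them so
that $D_1,\dots,D_r$ is a maximal generically independent subset, and set
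\[
\Lambda=D_1\wedge\dots\wedge D_r,\qquad Q=\prod_{\gamma\in G}\gamma\Lambda .
\]
The product is taken in the symmetric algebra of $\pi^*\bigwedge^rTV$. It is
nonzero and $G$-invariant. It therefore descends to a section of
$(TV^\circ)^{\otimes r|G|}$ of weight $-r|G|/L$. If $\Lambda$ vanished on a
divisor, so would $Q$. By Lemma~\ref{l:tensor}, the sections $D_1,\dots,D_r$ are
thus linearly independent outside a subset of codimension two.

Write $D_j=\sum_{i\leq r}c_{ji}D_i$. The $c_{ji}$ are regular in codimension one,
hence regular. They have weight zero, so they are constants. Consequently, the
span $U$ of $D_1,\dots,D_r$ over $\C$ is a representation of $G$, and evaluation
$U\to T_{\pi(x)}V$ is injective for $x$ outside a subset of codimension two. An
element of $G$ which fixes such a point $x$ does not change the values of
sections at $x$, so it acts trivially on $U$.

The kernel $G_0$ of this representation therefore contains the inertia groups of
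all prime divisors. Put $V'=\tilde\cM/G_0$ and $\Gamma=G/G_0$. The cover
$V'\to V=V'/\Gamma$ is \'etale in codimension one, and hence, by purity, over
$V^\circ$. The only point over $o$ is the vertex $o'$ of $V'$. The section $D_1$
descends to a nonzero vector field $D$ on $V'\setminus\{o'\}$, which extends to a
derivation of $\C[V']$ by normality. As it has weight $-1/L$, it is locally
nilpotent and generates an action of $\C$.

Suppose that this action fixes $o'$. The orbit of a general point projects to a
line in $V$, with components
\[
\sum_{j\geq0}\frac{s^j}{j!}\,D^jx_i .
\]
The function $D^jx_i$ has weight $d_i-j/L$. It is zero for $j>d_iL$. For $j=d_iL$
it is a constant vanishing at $o'$, so it is again zero. This line has degree less
than $L$, a contradiction.

Hence an automorphism of $V'$ carries $o'$ to a smooth point, and $V'$ is smooth.
Let $\mathfrak m$ be the ideal of $o'$. Any graded $\Gamma$-invariant complement
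of $\mathfrak m^2$ in $\mathfrak m$ then generates $\C[V']$ freely.
\end{proof}

\subsection{The smoothness theorems}

\begin{Theorem}\label{t:cone}
Let $V$ be a monotone cone with $a(p,L)>m-1$ for all periods. Then $V\cong\C^m$.
\end{Theorem}
\begin{proof}
By Proposition~\ref{p:exist} there is a line of least degree, and by
Lemma~\ref{l:dim} its discrepancy is an integer, so it is at least $m$. Hence
$V=\C^m/\Gamma$, with rational weights $w_j>0$ on $\C^m$. The ratio of $\Omega$ to
$(dz_1\wedge\dots\wedge dz_m)^{\otimes q}$ is a nowhere zero homogeneous function
on the simply connected space $\C^m\setminus\{0\}$. Its weight is therefore zero,
i.e., $A=\sum w_j$.

Suppose that $1\neq\gamma\in\Gamma$. Diagonalize it together with the grading,
with eigenvalues $e^{-2\pi i\theta_j}$ and $0<\theta_j<1$. Replacing $\gamma$ by
its inverse if necessary, we may assume $\sum\theta_j\leq m/2$. Let
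$L'=\min_j\theta_j/w_j$, and let $p'$ be the image of a basis vector at which the
minimum occurs. Then $(p',L')$ is a period with $\beta_j=\theta_j-w_jL'$. Its
discrepancy is $\sum\theta_j\leq m/2\leq m-1$, a contradiction.
\end{proof}

By Lemma~\ref{l:mld}, we obtain Theorem~\ref{i:mld}.

\begin{cor}\label{c:shokurov}
An isolated Fano cone $V$ of dimension $m\geq2$ with $\mld_oV>m-1$ is isomorphic
to $\C^m$.
\end{cor}

We now return to arbitrary Reeb fields. A \emph{weighted sphere} is the unit
sphere in $\C^m$ with contact form $\eta_0/\sum w_j|z_j|^2$, where $\eta_0$ is the
round contact form and $w_j>0$.

\begin{Theorem}\label{t:sasaki}
Let $S$ be a compact monotone Sasaki manifold with $a>m-1$ for all periods, and
let $\T$ be the closure of its Reeb flow. Then its cone is isomorphic to $\C^m$
with a diagonal action of $\T$, and its contact form is isomorphic to that of a
weighted sphere.
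\end{Theorem}
\begin{proof}
By Lemma~\ref{l:open} and Theorem~\ref{t:cone}, $V$ is smooth. A minimal set of
$\T$-homogeneous generators of $\C[V]$ identifies $V$ with $\C^m$, on which $\xi$
acts with positive weights $w_j$. Apply Lemma~\ref{l:theta} with $r=|z|$ and
$\xi''=\xi$, using the full diagonal torus.
\end{proof}

\begin{rem}
Proposition~\ref{p:quotient} is a characterization of finite quotients of weighted
projective spaces by orbifold rational curves, of the kind proposed in~\cite{LZ2}.
For the anticanonical cone over a Fano $n$-fold it recovers the theorem
of~\cite{CMSB} that $\PP^n$ is the only such manifold whose rational curves all have
anticanonical degree at least $n+1$. The smoothness of $V^\circ$ is used
throughout, and we make no claim about non-isolated cones.
\end{rem}

\section{Applications to contact spheres and Ricci-flat metrics}

We first record a standard observation.

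\begin{lemma}\label{l:bishop}
A Ricci-flat K\"ahler cone which is biholomorphic to $\C^m$ is flat.
\end{lemma}
\begin{proof}
The Reeb field is diagonalizable, with weights $w_j>0$. Ricci-flatness gives
$\sum w_j=m$, and the volume of the link is that of the round sphere divided by
$\prod w_j$; see~\cite{MSY}. Since $\prod w_j\leq1$, the link has at least the
round volume. It is therefore round, by the equality case of Bishop's inequality.
\end{proof}

\begin{cor}\label{c:contact}
Let $S$ be a compact Sasaki manifold contactomorphic to the standard sphere
$S^{2m-1}$, $m\geq2$. Then its cone is $\C^m$, and its contact form is isomorphic to
that of a weighted sphere. If $S$ is Einstein, then it is round.
\end{cor}
\begin{proof}
The contact manifold $S$ is the link of the normal isolated singularity $(V,o)$.
Since $H^2(S,\Z)=0$, this singularity is numerically $\Q$-Gorenstein.
McLean~\cite[Theorem~1.1]{McLean} proves that among such singularities with
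$H^1(S,\Q)=0$, the contact structure determines whether the minimal discrepancy is
nonnegative, and determines its value when it is. Comparison with $\C^m$ gives
$\mld_oV=m$. A numerically $\Q$-Gorenstein singularity with positive log
discrepancies is $\Q$-Gorenstein and klt~\cite{BdFFU}. So $V$ is an isolated Fano
cone, and Corollary~\ref{c:shokurov} applies. The other assertions follow from
Lemmas~\ref{l:theta} and~\ref{l:bishop}.
\end{proof}

A complete Ricci-flat K\"ahler manifold is \emph{asymptotically conical} if its
metric and complex structure converge at infinity, at a polynomial rate, to those
of a Ricci-flat K\"ahler cone with smooth link; see~\cite{CH}. The cone may be
irregular.

\begin{cor}\label{c:flat}
Every asymptotically conical Ricci-flat K\"ahler metric on $\C^m$, $m\geq2$, is flat.
\end{cor}
\begin{proof}
The asymptotic cone $V$ is an isolated Fano cone. Using the compactification
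theorem of~\cite{CH} and equivariant symplectic homology, Li and Zhou~\cite{LZ1}
prove that when the manifold is $\C^m$, the vertex of $V$ has minimal discrepancy
$m-1$, i.e., $\mld_oV=m$. By Corollary~\ref{c:shokurov} and Lemma~\ref{l:bishop},
$V$ is flat. The metric thus has asymptotic volume ratio $1$, and is flat by the
Bishop--Gromov theorem.
\end{proof}

\section{Finsler spheres of constant flag curvature}

Let $(M,F)$ be a compact simply connected Finsler manifold of dimension $n\geq3$,
with flag curvature $1$. We do not assume that $F$ is reversible.

\subsection{The geodesic flow}

Let $\varpi\colon\Sigma\to M$ be the unit sphere bundle and $\eta$ the Hilbert
form. Its Reeb field $\xi$ generates the geodesic flow $\phi_t$. For $v\in\Sigma$,
let $N_v\subset T_{\varpi(v)}M$ be the orthogonal complement of $v$ for the
fundamental tensor $g_v$. Each $u\in N_v$ has a vertical lift $u^V$ and a horizontal
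lift $u^H$. These lifts span complementary lagrangian subbundles of $\ker\eta$, and
$d\eta(u^V,w^H)=g_v(u,w)$.

Normal Jacobi fields satisfy $J''+J=0$. Writing $P_t$ for parallel transport along
geodesics, which is an isometry, we therefore have
\begin{equation}\label{e:jacobi}
d\phi_t(u^V\pm iu^H)=e^{\mp it}\bigl((P_tu)^V\pm i(P_tu)^H\bigr).
\end{equation}
In particular, $\phi_t$ preserves a riemannian metric on $\Sigma$, and $\phi_\pi$
preserves the fibres of $\varpi$. So $\phi_\pi$ covers a diffeomorphism $\alpha$ of
$M$. By Shen~\cite{Shen}, every geodesic is minimizing on intervals of length $\pi$.
Hence $\alpha$ has no fixed points, and every closed geodesic has length greater than
$\pi$.

For $\mu\in\C$, consider the complex distribution
\[
\cW_\mu=\{(1+\mu)u^V+i(1-\mu)u^H: u\in N\otimes\C\}.
\]
By~\eqref{e:jacobi}, $d\phi_t(\cW_\mu)=\cW_{e^{2it}\mu}$. As $\cW_1$ is the vertical
distribution, $\cW_\mu$ is involutive for $|\mu|=1$. Involutivity is a polynomial
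condition on $\mu$, so it holds for all $\mu$. The distribution $\cW_0$ is the CR
structure of Bryant~\cite{Bryant}.

\subsection{A complex cone of dimension \texorpdfstring{$n+1$}{n+1}}

Let $Z=\Sigma\times\R\times\{|\mu|<1\}$, with coordinate $\rho$ on $\R$. Let
$\hat\xi$ generate the flow $(v,\rho,\mu)\mapsto(\phi_tv,\rho,e^{2it}\mu)$, and put
\[
T^{0,1}Z=\cW_\mu\oplus\langle\partial_{\bar\mu},\,\partial_\rho+i\hat\xi\rangle,
\qquad \tau=e^{2\rho}\mu .
\]
This distribution is complementary to its conjugate. It is involutive because
$\cW_\mu$ is involutive, depends holomorphically on $\mu$, and is preserved by
$\hat\xi$. So $Z$ is a complex manifold of dimension $n+1$. The fields
$\partial_\rho$ and $\hat\xi=J\partial_\rho$ generate a holomorphic action of $\C$, for
which $\tau$ is a holomorphic submersion of weight $2$.

The form $d\rho+i\eta$ has type $(1,0)$, so $d^c\rho=\eta$ and $dd^c\rho=d\eta$. For
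real $u$ and $\bar w=(1+\mu)u^V+i(1-\mu)u^H$, we compute
\[
-i\,d\eta(w,\bar w)=2(1-|\mu|^2)\,g_v(u,u).
\]
Thus $dd^c\rho\geq0$, and its null space is spanned by $\partial_\rho$, $\xi$ and the
$\mu$-directions.

The level set $Y=\{\tau=1\}$ is $\Sigma\times(0,\infty)$, with $\rho=s$ and
$\mu=e^{-2s}$. Its complex structure is given by
\begin{equation}\label{e:Y}
T^{0,1}Y=\langle\partial_s+i\xi\rangle\oplus\{\cosh s\,u^V+i\sinh s\,u^H\}.
\end{equation}
The action of $\C$ identifies $Z\setminus\{\tau=0\}$ with $(Y\times\C)/\Z$, where the
generator of $\Z$ acts by $(v,s,w)\mapsto(\phi_\pi v,s,w-i\pi)$.

Let $\hat Y=Y\cup M$ be obtained from $\Sigma\times[0,\infty)$ by collapsing the
boundary along $\varpi$.

\begin{lemma}\label{l:fill}
The complex structure of $Y$ extends to $\hat Y$, and $M$ is totally real. Near $M$,
the function $s$ is comparable to the distance from $M$.
\end{lemma}
\begin{proof}
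Fix a real analytic structure on $M$ and a complexification $M_\C$. For
$v\in\Sigma$, substitute $t=-is$ in the Taylor series of the geodesic
$\varpi(\phi_tv)$. By Borel's lemma, there is a smooth map
$\Psi\colon\Sigma\times[0,\epsilon)\to M_\C$ with this Taylor series along $s=0$. In a
chart, $\Psi=x-isv+O(s^2)$. For small $\epsilon$, it therefore identifies
$\Sigma\times[0,\epsilon)$ with a neighbourhood of the boundary in the oriented real
blow-up of $M_\C$ along $M$.

For real $t$, the map $\varpi\circ\phi_t$ is annihilated by $\partial_t-\xi$ and by
$d\phi_{-t}\cW_1=\{\cos t\,u^V-\sin t\,u^H\}$. These identities persist for Taylor
series, and after the substitution $t=-is$. Hence the vector fields in~\eqref{e:Y}
annihilate the holomorphic coordinates $z\circ\Psi$ up to $O(s^\infty)$. Applied to
$\bar z\circ\Psi$, they give $2iv+O(s)$ and $s(2iu+O(s))$ respectively. So
$\Psi_*T^{0,1}Y$ is spanned by fields
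$\partial_{\bar z_k}+\sum_lb_{kl}\partial_{z_l}$, where the $b_{kl}$ are smooth on the
blow-up and vanish to infinite order at its boundary.

Such functions descend to smooth functions on $M_\C$ vanishing to infinite order
along $M$. We obtain a smooth almost complex structure across $M$, which agrees there
with that of $M_\C$. It is integrable by continuity.
\end{proof}

The closure $H$ of the group generated by $\phi_\pi$ is compact. It preserves the
fibres of $\varpi$ and the distribution~\eqref{e:Y}. It therefore acts on $\hat Y$ by
homeomorphisms which are holomorphic off $M$, hence by biholomorphisms. We set
\[
V^\circ=Z\cup(\hat Y\times\C)/\Z .
\]
This is a complex manifold. The action of $\C$ and the submersion $\tau$ extend to it,
and $V^\circ\setminus Z$ is an invariant submanifold of real codimension $n$.

\begin{lemma}\label{l:potential}
$V^\circ$ is the cone of a compact Sasaki manifold $S$ with Reeb field $\hat\xi$. This
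Sasaki manifold is monotone, with $A=n+1$.
\end{lemma}
\begin{proof}
On $Z$, put $r^2=e^{2\rho}+|\tau|^2e^{-2\rho}$ and
$\vartheta=d\tau-2\tau\,\partial\rho$. Then
\[
i\partial\bar\partial r^2=2e^{2\rho}(1-|\mu|^2)\,i\partial\bar\partial\rho
+4e^{2\rho}\,i\partial\rho\wedge\bar\partial\rho+e^{-2\rho}\,i\vartheta\wedge\bar\vartheta .
\]
This form is positive, since $\partial\rho$ and $d\tau$ are independent on the null space
of $i\partial\bar\partial\rho$.

Where $\tau\neq0$ we have $r^2=2|\tau|e^{h_0}$, with $h_0=\log\cosh2s$ strictly
plurisubharmonic on $Y$. It remains to smooth $h_0$ along $M$. By Lemma~\ref{l:fill} and
averaging over $H$, there is a smooth $H$-invariant strictly plurisubharmonic function
$\psi$ on some neighbourhood $\{s\leq s_1\}$ of $M$ with $0\leq\psi\leq h_0/2$. For small
$\delta>0$, a regularized maximum $h$ of $h_0$ and $\psi+\delta$ equals $\psi+\delta$ near
$M$ and $h_0$ near $s=s_1$. Replacing $h_0$ by $h$ gives a smooth cone potential $r$ on
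$V^\circ$. Its unit level set $S$ is compact.

Let $u_1,\dots,u_{n-1}$ be an oriented orthonormal basis of $N_v$. The vectors
$\partial_\rho$, $\partial_\mu$ and $u_j^V-iu_j^H$ form a basis of $T_\C Z/T^{0,1}Z$, and
their wedge product does not depend on the choice of the $u_j$. By~\eqref{e:jacobi}, the
flow of $\hat\xi$ multiplies it by $e^{2it}e^{i(n-1)t}$. Its dual is thus a nowhere zero
section of $K_Z$ of weight $n+1$. By continuity, it is an eigenvector for the closure $\T$
of the flow, with some character $\chi$.

Hence the twist of $K_{V^\circ}|_S$ by $\chi$ which makes this section invariant is
$\T$-equivariantly trivial over $S\cap Z$. The complement of $S\cap Z$ has codimension
$n\geq3$, so restriction $H^2_\T(S,\Z)\to H^2_\T(S\cap Z,\Z)$ is injective. Equivariant
line bundles are classified by their first Chern class, so the twisted bundle is trivial
over $S$.
\end{proof}

\begin{lemma}\label{l:convex}
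Every period of $S$ has discrepancy at least $n+1$.
\end{lemma}
\begin{proof}
If $L\geq1$, then $a\geq AL\geq n+1$. Let $0<L<1$. If $\tau(p)\neq0$, then
$e^{4\pi iL}=1$, so $L=\frac12$ and $\phi_\pi$ has a fixed point in $\hat Y$. This is
impossible, as $\alpha$ has no fixed points.

Thus $\mu(p)=0$, and $p$ lies over a closed geodesic of length $2\pi L$. In particular
$L>\frac12$. Its holonomy lies in $SO(n-1)$, so we can write its eigenvalues as
$e^{2\pi i\theta_j}$ with $|\theta_j|\leq\frac12$ and $\sum\theta_j=0$.
By~\eqref{e:jacobi}, the return map on $T_pV$ has eigenvalues $1$, $e^{4\pi iL}$ and
$e^{2\pi i(L+\theta_j)}$. Since $A=n+1$ and $L+\theta_j>0$, we get
\[
a(p,L)=\lceil2L\rceil+\sum_{j=1}^{n-1}\lceil L+\theta_j\rceil\geq2+(n-1).\qedhere
\]
\end{proof}

\subsection{Conjugacy to a Katok flow}

\begin{Theorem}\label{t:finsler}
The contact form $\eta$ on $\Sigma$ is isomorphic to the Hilbert form of a Katok metric
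on $S^n$.
\end{Theorem}
\begin{proof}
By Lemmas~\ref{l:potential} and~\ref{l:convex}, Theorem~\ref{t:sasaki} applies with
$m=n+1$. So $V=\C^{n+1}$, with $\hat\xi$ acting diagonally with positive weights. The
function $\tau$ is a weighted homogeneous polynomial of weight $2$, without critical
points away from the origin. Its fibre $\tau^{-1}(1)=\hat Y$ retracts onto $M$, so its
$n$th Betti number is $1$. Hence $\tau$ has Milnor number $1$ at the
origin~\cite{Milnor}, i.e., its quadratic part $\tau_2$ is nondegenerate.

We may assume that $\tau=\tau_2$. Indeed, let $\tau_k$ be the first nonzero term of
ordinary degree $k\geq3$. By Euler's identity, $\tau_k=d\tau_2(X)$, where $X$ is $1/k$
times the gradient of $\tau_k$ with respect to the Hessian of $\tau_2$. The map
$z\mapsto z-X(z)$ is an automorphism which preserves the weights, and it removes
$\tau_k$. The monomials of weight $2$ have bounded degree, so this process stops.

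The form $\tau_2$ pairs the weight spaces of $w$ and $2-w$ nondegenerately. The weights
are therefore $1\pm a_j$ with $0\leq a_j<1$, together with a weight $1$ if $n$ is even.
In suitable linear coordinates, $\tau=\sum z_j^2$ and $\hat\xi=\xi_0+W$. Here $\xi_0$
generates multiplication by $e^{it}$, and $W\in\mathfrak{so}(n+1)$ has rotation speeds
$a_j$.

Now consider the cone $X^\circ=\{\tau=0\}\setminus\{0\}$. By construction it is
$\Sigma\times\R$, and $e^\rho$ is a potential for $\hat\xi$ with contact form $\eta$. It
is also the standard quadric cone, on which $|z|/\sqrt2$ is a potential for $\xi_0$.
Writing $z=x-ip$, the unit level set of this potential is the unit cotangent bundle
\[
\{(x,p):|x|=|p|=1,\ \langle x,p\rangle=0\}
\]
of the round sphere, with contact form $\eta_0=\langle p,dx\rangle$. We have
$\eta_0(\hat\xi)=1+\langle p,Wx\rangle>0$, so $\hat\xi$ is in the Reeb cone of a maximal
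torus of $S^1\times SO(n+1)$. By Lemma~\ref{l:theta}, $\eta$ is isomorphic to
\[
\frac{\eta_0}{1+\langle p,Wx\rangle}.
\]
Under radial projection, this is the restriction of the Liouville form to
$\{|p|+\langle p,Wx\rangle=1\}$, which is the Hilbert form of the Katok metric associated
to $W$.
\end{proof}

\end{document}
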